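\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Blum--Hanson problem for $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $1<p<\infty$, $p\ne2$. We construct an invertible isometry of
$L_p(0,1)$ whose powers tend weakly to zero, but whose averages along a
fixed subsequence fail to tend to zero in norm at every nonzero vector.
This gives a negative answer to the Blum--Hanson problem for $L_p$. We
also prove the optimal substitute for the Blum--Hanson theorem, for all
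contractions of all noncommutative $L_p$-spaces, and determine the sets of
exponents at which one weighted transformation can violate that theorem.
\end{abstract}
\maketitle

\section{Introduction}

The starting point is a classical characterization of mixing. Blum and
Hanson~\cite{BH} proved that a probability-preserving transformation is
mixing if and only if the mean ergodic theorem, with constant limits, holds
along every subsequence of its iterates. For a linear contraction $T$ of a
Banach space $X$ and a vector $x\in X$, the corresponding condition is
\begin{equation}\label{eq:BH}
 \lim_{N\to\infty}\left\|\frac1N\sum_{k=1}^N T^{n_k}x\right\|=0
 \qquad\text{for all integers }1\le n_1<n_2<\cdots.
\end{equation}
It forces $T^nx\to0$ weakly. The space $X$ has the \emph{Blum--Hanson
property} if the converse holds for all $T$ and $x$. Call $T$ \emph{weakly
stable} if $T^nx\to0$ weakly for every $x$. The space $X$ has the
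\emph{conditional Blum--Hanson property} if all its weakly stable
contractions satisfy \eqref{eq:BH} at every vector; see~\cite{LMP}.

Hilbert spaces have the Blum--Hanson property, by results of Jones and
Kuftinec~\cite{JK} and of Akcoglu and Sucheston~\cite{AS72}. The latter
paper also gives the conditional property for $L_1$. For $1<p<\infty$,
Akcoglu and Sucheston~\cite{AS75} proved \eqref{eq:BH} for weakly stable
\emph{positive} contractions of $L_p$. Bellow~\cite{Bellow} simplified
their proof, and Yeadon and Kopp~\cite{YK} treated tracial noncommutative
$L_p$-spaces.

Akcoglu, Huneke and Rost~\cite{AHR} found a counterexample on a space
$C(K)$. M\"uller and Tomilov~\cite{MT} showed that \eqref{eq:BH} can fail
for weakly stable power bounded operators on Hilbert space. They also
proved that $\ell_p$, $1\le p<\infty$, has the Blum--Hanson property.
Lef\`evre, Matheron and Primot~\cite{LMP} obtained further examples from a
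condition of asymptotic smoothness, which $L_p(0,1)$ does not satisfy for
$p\ne2$. To our knowledge, the following question has been open since
\cite{AS75}; it is discussed in \cite{MT,LMP} and in Grivaux's
survey~\cite{Grivaux}.
\begin{quote}
Does $L_p(0,1)$, $1<p<\infty$, $p\ne2$, have the Blum--Hanson property, or
at least the conditional one?
\end{quote}

We show that both answers are negative, and we compute the exact size of
the failure. With $1/p+1/p'=1$, put
\begin{equation}\label{eq:beta}
 \beta_p\coloneqq\max_{t>0}
 \frac{|1-t^{2-p}|}{(1+t)^{1/p}(1+t^{1-p})^{1/p'}}.
\end{equation}
Then $\beta_2=0$ and $0<\beta_p<1$ for $p\ne2$. For instance,
$\beta_4=(4/27)^{1/4}$.

\begin{theorem}\label{thm:example}
Let $1<p<\infty$, $p\ne2$. There are a weakly stable invertible isometry
$T$ of $L_p(0,1)$ and integers $1\le n_1<n_2<\cdots$ such that
\[
 \limsup_{N\to\infty}\left\|\frac1N\sum_{k=1}^N T^{n_k}f\right\|_p
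 =\beta_p\left\|f\right\|_p\qquad(f\in L_p(0,1)).
\]
\end{theorem}

No contraction behaves worse, even in the noncommutative setting. For
$p=2$ the next statement is the Hilbert space theorem.

\begin{theorem}\label{thm:upper}
Let $\mathcal M$ be an arbitrary von Neumann algebra and $1<p<\infty$. Let
$T$ be a contraction of $L_p(\mathcal M)$, and suppose that
$x\in L_p(\mathcal M)$ satisfies $T^nx\to0$ weakly. Then
\begin{equation}\label{eq:upper}
 \limsup_{N\to\infty}\ \sup_{A\subset\mathbb N,\ |A|=N}
 \left\|\frac1N\sum_{n\in A}T^nx\right\|_p\le\beta_p\left\|x\right\|_p.
\end{equation}
\end{theorem}

The example has a consequence in the original setting of Blum and Hanson.
It covers $L_1$, where the conditional property holds.

\begin{corollary}\label{cor:stable}
Let $1\le r<p<2$. There are an invertible measure-preserving
transformation $\tau$ of $(0,1)$, a nonzero $f\in L_r(0,1)$ and integers
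$1\le n_1<n_2<\cdots$ such that $f\circ\tau^n\to0$ weakly in $L_r(0,1)$ and
\[
 \limsup_{N\to\infty}\left\|\frac1N\sum_{k=1}^N f\circ\tau^{n_k}\right\|_r
 =\beta_p\left\|f\right\|_r.
\]
These averages do not tend to zero in measure.
\end{corollary}

By the Hilbert space theorem, no such $f$ belongs to $L_2(0,1)$. We also
obtain a classification.

\begin{corollary}\label{cor:classification}
\leavevmode
\begin{enumerate}
\item[(i)] Let $\mu$ be a $\sigma$-finite measure and $1\le p<\infty$. Then
$L_p(\mu)$ has the Blum--Hanson property if and only if $p=2$ or $\mu$ is
purely atomic. For $p>1$ the same condition characterizes the conditional
property.
\item[(ii)] Let $1<p<\infty$, $p\ne2$, and let $\mathcal M$ have a faithful
normal state with diffuse centralizer. Then equality holds in
\eqref{eq:upper} for some weakly stable contraction of $L_p(\mathcal M)$
and some $x\ne0$.
\end{enumerate}
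\end{corollary}

Part (ii) applies to all factors with separable predual which are not of
type I; for type III see \cite[Theorem~11.1]{HS}. We do not decide whether
the Schatten class $S_p$ has the Blum--Hanson property.

The proofs of Lemma~\ref{lem:asymmetry} and Theorem~\ref{thm:exponents} use
an idea from Huang's recent paper~\cite{Huang} on subsequence
selection in noncommutative $L_p$-spaces. Using polar decompositions, he
lifts a weakly null sequence to analytic functions on a strip. A
subsequence of the lifts has an analytic weak limit, which is known to
vanish at the original exponent only. He subtracts this limit, proves
estimates at each boundary point, and integrates them against harmonic
measure \cite[Lemmas~3.3 and~3.4]{Huang}.

For Theorem~\ref{thm:exponents}, we apply this lifting to orbits. Let $\tau$ be an invertible nonsingular
transformation of a standard probability space $(\Omega,\mu)$, and let
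$w>0$ be defined by $\int w\,(f\circ\tau)\,d\mu=\int f\,d\mu$. For a
measurable function $\sigma$ of modulus one, put
\begin{equation}\label{eq:Tz}
 T_zf\coloneqq\sigma w^z\,(f\circ\tau)\qquad(0<\Re z<1).
\end{equation}
Then $T_z$ is an invertible isometry of $L_{1/\Re z}(\mu)$. By the
Banach--Lamperti theorem~\cite{Lamperti}, every invertible isometry of
$L_p(0,1)$, $p\ne2$, has the form $T_{1/p}$. The lift of an orbit of
$T_{1/p}$ is an orbit of $T_z$.

If the weak limits of the lifts vanish identically, Huang's argument
carries the Hilbert space theorem over to $L_p$. Otherwise they cannot be
subtracted, since the difference is no longer an orbit. We show that this
obstruction can be prescribed (Proposition~\ref{prop:realization}). Given a
suitable analytic function $G$, we build a system whose correlations
contain the factor $G(z)G(1-z)$, while some of its averages have size at
least $|G(z)|$. A counterexample therefore comes from any such $G$ which
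vanishes at $1/p'$ and not at $1/p$. The same lifting bounds $|G(1/p)|$,
which gives Theorem~\ref{thm:upper}. It also identifies the possible sets
of exceptional exponents.

\begin{theorem}[Exceptional exponents]\label{thm:exponents}
For a nonempty set $E\subset(1,\infty)$ the following are equivalent.
\begin{enumerate}
\item[(i)] There is a family \eqref{eq:Tz} such that, for each $p\in E$,
the isometry $T_{1/p}$ of $L_p(\mu)$ is weakly stable and fails
\eqref{eq:BH} at some vector.
\item[(ii)] $2\notin E$ and $\sum_{p\in E}\frac1{pp'}<\infty$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

We use complex scalars. The isometry of Theorem~\ref{thm:example}
preserves real functions, so it is also a counterexample in real $L_p$.
Throughout,
\[
 \Sigma\coloneqq\{z\in\mathbb C:0<\Re z<1\}.
\]

By $L_p(\mathcal M)$ we mean Haagerup's space, with its functional $\Tr$ on
$L_1(\mathcal M)$; see \cite{Terp,Hiai}. Powers of a positive element $a$
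are taken on its support $s(a)$. Besides H\"older's inequality and the
tracial property of $\Tr$, we need three standard facts. Let
$a,b\in L_1(\mathcal M)_+$.
\begin{enumerate}
\item[(F1)] The map $z\mapsto b^{1-z}a^z$ is analytic from $\Sigma$ to
$L_1(\mathcal M)$ \cite[Lemma~9.20]{Hiai}.
\item[(F2)] The formula $U_t\zeta=b^{-it}\zeta a^{it}$ defines a strongly
continuous unitary group on $s(b)L_2(\mathcal M)s(a)$. It consists of the
imaginary powers of a relative modular operator \cite[Chapter~10]{Hiai}.
\item[(F3)] For $1<p<\infty$, the space $L_p(\mathcal M)$ and its dual
$L_{p'}(\mathcal M)$ are uniformly convex \cite[Section~5]{PX}.
\end{enumerate}

For $0\ne x\in L_p(\mathcal M)$, let $j(x)$ be the unique functional of
norm one with $j(x)(x)=\left\|x\right\|_p$. By (F3), $j$ is uniformly
continuous on $\{\left\|x\right\|_p\ge1/2\}$. If $\left\|x\right\|_p=1$ and
$x=ua^{1/p}$ is the polar decomposition, then
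\begin{equation}\label{eq:norming}
 j(x)(y)=\Tr(a^{1/p'}u^*y)\qquad(y\in L_p(\mathcal M)).
\end{equation}

We record some properties of $\beta_p$. The quotient in \eqref{eq:beta}
tends to zero as $t\to0$ and as $t\to\infty$, so the maximum exists. The
substitution $t\mapsto t^{1-p}$ shows that $\beta_{p'}=\beta_p$. For $p=4$
the fourth power of the quotient is $(v-2)^2/(v-1)^3$ with $v=t+1/t$, and
this is largest at $v=4$.

Let $t$ attain the maximum, and put
$c\coloneqq\bigl((1+t^{1-p})/(1+t)\bigr)^{1/p}$. Let $\xi$ be a random
variable with values $c$ and $-ct$, taken with probabilities in the ratio
$1:t^{1-p}$. Direct computation gives
\begin{equation}\label{eq:xi}
 \mathbb E|\xi|^p=1,\qquad
 \mathbb E\bigl(\sgn(\xi)\,|\xi|^{p-1}\bigr)=0,\qquad
 |\mathbb E\xi|=\beta_p.
\end{equation}
Since $\xi$ is not constant, $\beta_p<1$.

\section{Proofs of the main results}

\subsection{Analytic lifts and norming functionals}

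The first two lemmas concern scalar functions on the strip.

\begin{lemma}\label{lem:mellin}
Let $G$ be analytic on $\Sigma$. Suppose that for each $\theta\in(0,1)$
there is a complex measure $\nu_\theta$ on $\mathbb R$, of total variation
at most $C$, such that $G(\theta+it)=\int e^{it\lambda}\,d\nu_\theta(\lambda)$
for $t\in\mathbb R$. Then there is a complex measure $\nu$ on $(0,\infty)$
with
\begin{equation}\label{eq:mellin}
 G(z)=\int s^z\,d\nu(s)\quad(z\in\Sigma),\qquad
 \int d|\nu|\le C,\qquad \int s\,d|\nu|(s)\le C.
\end{equation}
\end{lemma}

\begin{proof}
For $\chi\in C_c^\infty(\mathbb R)$, put
$H(z)\coloneqq\frac1{2\pi}\int\chi(\lambda)e^{-z\lambda}\,d\lambda$. This
function is entire and rapidly decreasing in $\Sigma$. Fourier inversion
gives
\[
 \int_{\mathbb R}G(\theta+it)H(\theta+it)\,dt
 =\int\chi(\lambda)e^{-\theta\lambda}\,d\nu_\theta(\lambda).
\]
Since $|G|\le C$, Cauchy's theorem shows that the left side does not depend
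on $\theta$. Hence neither does the locally finite measure
$e^{-\theta\lambda}d\nu_\theta(\lambda)$. Let $\nu$ be its image under
$\lambda\mapsto e^\lambda$. Then $G(z)=\int s^z\,d\nu(s)$ on $\Sigma$, and
$\int s^\theta\,d|\nu|\le C$ for $0<\theta<1$. Fatou's lemma gives the
bounds at $\theta=0$ and $\theta=1$.
\end{proof}

\begin{lemma}\label{lem:two-point}
Let $1<p<\infty$, and let $G$ satisfy \eqref{eq:mellin} with $C=1$. If
$G(1/p')=0$, then $|G(1/p)|\le\beta_p$.
\end{lemma}

\begin{proof}
The case $p=2$ is trivial. The function $G(1-z)$ also satisfies
\eqref{eq:mellin} with $C=1$, for the image of $s\,d\nu(s)$ under
$s\mapsto1/s$. Since $\beta_p=\beta_{p'}$, we may assume that $p>2$, so
that $0<1/p<1/p'<1$.

Multiply $\nu$ by a scalar of modulus one and take its real part. In this
way we may assume that $\nu=\nu_+-\nu_-$ is real and that $G(1/p)>0$. Both
parts of this Jordan decomposition are nonzero, because $G(1/p')=0$. The
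functions
\[
 M_\pm(\theta)\coloneqq\log\int s^\theta\,d\nu_\pm(s)
\]
are convex on $[0,1]$ and agree at $1/p'$.

Let $L_+$ be the affine function which agrees with $M_+$ at $0$ and $1/p'$.
Let $L_-$ be the one which agrees with $M_-$ at $1/p'$ and $1$. By
convexity,
\[
 L_+(1/p)\ge M_+(1/p),\qquad L_-(1/p)\le M_-(1/p),\qquad
 L_+(1)\le M_+(1),\qquad L_-(0)\le M_-(0).
\]
Since $L_+(1/p')=L_-(1/p')$, there are $m,u,t>0$ with
\[
 e^{L_+(\theta)}=mu^\theta,\qquad
 e^{L_-(\theta)}=mt^{1-p}(ut^p)^\theta.
\]
Evaluating at $\theta=0$, $1$ and $1/p$, we obtain
\[
 m(1+t^{1-p})\le1,\qquad mu(1+t)\le1,\qquad
 G(1/p)\le mu^{1/p}(1-t^{2-p}).
\]
As $mu^{1/p}=m^{1/p'}(mu)^{1/p}$, the last quantity is at most $\beta_p$.
\end{proof}

The next lemma measures the asymmetry of Birkhoff orthogonality in
$L_p(\mathcal M)$; constants of this kind are studied in \cite{CW}. The
passage from a pair of operators to a scalar measure is modelled on the one
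used by Nussbaum and Szko\l a~\cite{NS} for pairs of states.

\begin{lemma}\label{lem:asymmetry}
Let $1<p<\infty$ and $\gamma>\beta_p$. There is $\delta>0$ such that, for
all nonzero $x,y\in L_p(\mathcal M)$,
\[
 |j(x)(y)|\le\delta\left\|y\right\|_p
 \quad\Longrightarrow\quad
 |j(y)(x)|\le\gamma\left\|x\right\|_p.
\]
\end{lemma}

\begin{proof}
We may take $x$ and $y$ of norm one, with polar decompositions
$x=ua^{1/p}$ and $y=vb^{1/p}$. Pair the lifts $ua^z$ and $vb^z$ by setting
\[
 G(z)\coloneqq\Tr(b^{1-z}v^*ua^z)
 =\Tr\bigl(v^*(vbv^*)^{1-z}(uau^*)^zu\bigr)\qquad(z\in\Sigma).
\]
This function is analytic by (F1). By \eqref{eq:norming},
\[
 G(1/p)=j(y)(x),\qquad G(1/p')=\overline{j(x)(y)}.
\]
Fix $\theta\in(0,1)$ and put
\[
 \zeta_1\coloneqq b^{(1-\theta)/2}v^*u\,a^{\theta/2},\qquad
 \zeta_2\coloneqq b^{(1-\theta)/2}a^{\theta/2}.
\]
By H\"older's inequality, both vectors lie in the unit ball of
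$s(b)L_2(\mathcal M)s(a)$. With $U_t$ as in (F2), the tracial property gives
\[
 G(\theta+it)=\Tr(\zeta_2^*\,U_t\zeta_1)\qquad(t\in\mathbb R).
\]
By Stone's theorem, $G$ satisfies the hypothesis of Lemma~\ref{lem:mellin}
with $C=1$. Lemma~\ref{lem:two-point} now shows that
\begin{equation}\label{eq:exact}
 j(x)(y)=0\quad\Longrightarrow\quad|j(y)(x)|\le\beta_p.
\end{equation}

If $|j(x)(y)|\le\delta\le1/2$, put $y'\coloneqq y-j(x)(y)\,x$. Then
$j(x)(y')=0$ and $\left\|y-y'\right\|_p\le\delta$. Apply \eqref{eq:exact}
to $x$ and $y'/\left\|y'\right\|_p$, and use the uniform continuity of $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

The outline is that of \cite{AS75,Bellow}. There, positivity makes
approximate orthogonality symmetric. We use Lemma~\ref{lem:asymmetry}
instead.

\begin{proof}
Put $u_n\coloneqq T^nx$. The norms $\left\|u_n\right\|_p$ decrease to some
$\rho\le\left\|x\right\|_p$, and we may assume that $\rho>0$. After dividing
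$x$ by $\rho$, it suffices to bound the left side of \eqref{eq:upper} by
$\beta_p$ when $\rho=1$.

\medskip
\noindent\textbf{Step 1.} We show that for each $\varepsilon\in(0,1]$ there
is $L\in\mathbb N$ such that
\begin{equation}\label{eq:forward}
 \left\|u_n\right\|_p\le1+\varepsilon,\qquad |j(u_n)(u_m)|\le\varepsilon
 \qquad(n\ge L,\ m\ge n+L).
\end{equation}

By (F3), there is $\eta\in(0,\varepsilon]$ such that functionals $f,g$ of
norm at most one with $\left\|f+g\right\|\ge2/(1+\eta)$ satisfy
$\left\|f-g\right\|\le\varepsilon/4$. Fix $n_0$ with
$\left\|u_{n_0}\right\|_p\le1+\eta$, and put $g\coloneqq j(u_{n_0})$. For
$n\ge n_0$, the functional $f\coloneqq(T^*)^{n-n_0}j(u_n)$ has norm at most
one, and $f(u_{n_0})=\left\|u_n\right\|_p\ge1$. Also $g(u_{n_0})\ge1$. Hence
$\left\|f-g\right\|\le\varepsilon/4$, and for $m\ge n$,
\[
 |j(u_n)(u_m)|=|f(u_{n_0+m-n})|\le|g(u_{n_0+m-n})|+\varepsilon/2.
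\]
The first term on the right tends to zero as $m-n\to\infty$. This proves
\eqref{eq:forward}.

\medskip
\noindent\textbf{Step 2.} Fix $\gamma>\beta_p$. We find $K,L\in\mathbb N$
such that
\begin{equation}\label{eq:separated}
 \left\|u_{m_1}+\cdots+u_{m_k}\right\|_p\le\gamma k+2K
\end{equation}
whenever $m_1>\cdots>m_k\ge L$ and consecutive terms differ by at least $L$.

Choose $\gamma'\in(\beta_p,\gamma)$, and let $\delta$ be given by
Lemma~\ref{lem:asymmetry} for $\gamma'$. Take
\[
 \varepsilon\coloneqq\min\{1,\gamma\delta/2,\gamma/\gamma'-1\},\qquad
 K\ge4/(\gamma\delta),
\]
and let $L$ be as in Step~1. Put $s_k\coloneqq u_{m_1}+\cdots+u_{m_k}$ and
argue by induction on $k$. The estimate is clear if $k\le K$ or if
$\left\|s_k\right\|_p\le\gamma k$. In the remaining case,
\eqref{eq:forward} gives
\[
 |j(u_{m_k})(s_k)|\le2+k\varepsilon\le\gamma\delta k
 \le\delta\left\|s_k\right\|_p.
\]
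Therefore $|j(s_k)(u_{m_k})|\le\gamma'(1+\varepsilon)\le\gamma$, and
\[
 \left\|s_k\right\|_p=j(s_k)(s_{k-1})+j(s_k)(u_{m_k})
 \le\left\|s_{k-1}\right\|_p+\gamma.
\]
This completes the induction.

\medskip
\noindent\textbf{Step 3.} We pass to an arbitrary finite set
$A\subset\mathbb N$.

Remove the elements smaller than $L$, and split the rest into residue
classes modulo $L$. Applying \eqref{eq:separated} to each class, we get
\[
 \left\|\sum_{n\in A}u_n\right\|_p\le L\left\|x\right\|_p+\gamma|A|+2KL.
\]
Divide by $|A|$, let $|A|\to\infty$, and then let $\gamma\downarrow\beta_p$.
\end{proof}

\subsection{Isometries with prescribed weak limits}

We use an infinite product of periodic systems, each with a changed
density. Nonsingular products of this type rest on Kakutani's
theorem~\cite{Kakutani} and are studied, for example, in~\cite{DL}. We
verify directly everything that we need.

\begin{proposition}\label{prop:realization}
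For $k\in\mathbb N$, let $(\Xi_k,P_k)$ be a standard probability space. Let
$\sigma_k:\Xi_k\to\{-1,1\}$ and $h_k:\Xi_k\to(0,\infty)$ be measurable, with
$\int h_k\,dP_k=1$. Put
\[
 G_k(z)\coloneqq\int\sigma_kh_k^z\,dP_k\qquad(z\in\Sigma).
\]
There are a family \eqref{eq:Tz} with real $\sigma$, on a nonatomic standard
probability space, and integers $1\le n_1<n_2<\cdots$ such that the
following hold for every $p\in(1,\infty)$.
\begin{enumerate}
\item[(a)] If $G_k(1/p)G_k(1/p')=0$ for all $k$, then $T_{1/p}$ is weakly
stable on $L_p(\mu)$.
\item[(b)] For every $f\in L_p(\mu)$,
\[
 \limsup_{N\to\infty}\left\|\frac1N\sum_{i=1}^NT_{1/p}^{n_i}f\right\|_p
 \ge\limsup_{k\to\infty}|G_k(1/p)|\,\left\|f\right\|_p.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Set
\[
 \ell_1\coloneqq2,\qquad \ell_{k+1}\coloneqq2^{k+1}k!\,\ell_k,\qquad
 r_k\coloneqq2\ell_{k+1}/\ell_k.
\]

\medskip
\noindent\textbf{Step 1.} We define the $k$th factor.

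Let $\Omega_k\coloneqq\Xi_k^{\mathbb Z/r_k\mathbb Z}\times
\{0,\ldots,\ell_k-1\}$. Let $\mathbb P_k$ be the product of $r_k$ copies of
$P_k$ and the uniform probability. Define
\[
 \tau_k(\omega,t)\coloneqq
 \begin{cases}
 (\omega,t+1),&t<\ell_k-1,\\
 \bigl((\omega_{i+1})_i,0\bigr),&t=\ell_k-1.
 \end{cases}
\]
This bijection preserves $\mathbb P_k$, and $\tau_k^{2\ell_{k+1}}$ is the
identity. For $0\le\Re z\le1$ and $n\ge0$, put
\[
 e_{k,z}(\omega,t)\coloneqq\sigma_k(\omega_0)h_k(\omega_0)^z,\qquad
 c_{k,z}^{(n)}\coloneqq\frac{e_{k,z}\circ\tau_k^n}{e_{k,z}},\qquad
 d\mu_k\coloneqq h_k(\omega_0)\,d\mathbb P_k.
\]
Then
\begin{equation}\label{eq:index}
 e_{k,z}\circ\tau_k^n(\omega,t)=\sigma_k(\omega_i)h_k(\omega_i)^z,
 \qquad i=\lfloor(t+n)/\ell_k\rfloor\bmod r_k.
\end{equation}
In particular, $c_{k,z}^{(n)}=1$ outside the set $\{t+n\ge\ell_k\}$. This
set depends only on $t$, and its measure for both $\mathbb P_k$ and $\mu_k$
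is at most $n/\ell_k$.

For $1\le p<\infty$, multiplication by $e_{k,1/p}$ is an isometry of
$L_p(\mu_k)$ onto $L_p(\mathbb P_k)$. Consequently,
\begin{equation}\label{eq:factor}
 \left\|c_{k,1/p}^{(n)}\right\|_{L_p(\mu_k)}=1,\qquad
 \left\|c_{k,1/p}^{(n)}-1\right\|_{L_p(\mu_k)}\le2(n/\ell_k)^{1/p}.
\end{equation}
If $\ell_k\le n\le\ell_{k+1}$, the index in \eqref{eq:index} lies between
$1$ and $r_k/2$, so $\omega_i$ is independent of $\omega_0$. Since
$\sigma_k^{-1}=\sigma_k$, we obtain
\begin{equation}\label{eq:correlation}
 \int c_{k,z}^{(n)}\,d\mu_k=G_k(z)\,G_k(1-z)
 \qquad(z\in\Sigma,\ \ell_k\le n\le\ell_{k+1}).
\end{equation}

\medskip
\noindent\textbf{Step 2.} We form the product.

Let $(\Omega,\mu)\coloneqq\prod_k(\Omega_k,\mu_k)$ and
$\tau\coloneqq\prod_k\tau_k$. This is a standard probability space. It is
nonatomic because the variables $t$ of the factors are independent and
uniform. By the Borel--Cantelli lemma, the product
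\[
 c_z^{(n)}\coloneqq\prod_{k\ge1}c_{k,z}^{(n)}
\]
has, almost everywhere, only finitely many factors different from one. Its
factors are independent. Telescoping, \eqref{eq:factor} and Fatou's lemma
therefore give
\begin{equation}\label{eq:tail}
 \left\|\prod_{m>k}c_{m,1/p}^{(n)}-1\right\|_p
 \le2\sum_{m>k}(n/\ell_m)^{1/p}\qquad(1\le p<\infty).
\end{equation}
In particular, the partial products converge to $c_{1/p}^{(n)}$ in
$L_p(\mu)$.

Put $\sigma\coloneqq c_0^{(1)}$ and $w\coloneqq|c_1^{(1)}|$, so that
$c_z^{(1)}=\sigma w^z$. By a cylinder function we mean a bounded measurable
function of finitely many factors. If $f$ is one, then for all large $K$
the invariance of the measures $\mathbb P_k$ gives
\[
 \int\prod_{k\le K}\bigl|c_{k,1}^{(1)}\bigr|\,(f\circ\tau)\,d\mu
 =\int f\,d\mu.
\]
Letting $K\to\infty$, we see that $\tau$ carries $w\mu$ to $\mu$. As $w>0$,
the bijection $\tau$ is nonsingular. Thus \eqref{eq:Tz} defines a family of
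invertible isometries, and
\[
 T_z^nf=c_z^{(n)}\,(f\circ\tau^n)\qquad(n\ge0).
\]

\medskip
\noindent\textbf{Step 3.} We prove (a).

Let $f,g$ be cylinder functions of the first $m$ factors, and let
$n\ge\ell_{m+1}$. Choose $k>m$ with $\ell_k\le n\le\ell_{k+1}$. The function
$g\,T_{1/p}^nf$ is the product of $c_{k,1/p}^{(n)}$ and an integrable
function of the other factors. By \eqref{eq:correlation},
\[
 \int g\,T_{1/p}^nf\,d\mu=0.
\]
Cylinder functions are dense in $L_p(\mu)$ and in $L_{p'}(\mu)$, so
$T_{1/p}$ is weakly stable.

\medskip
\noindent\textbf{Step 4.} We prove (b).

Let
\[
 A_k\coloneqq\{2a\ell_k:1\le a\le k!\}\subset(\ell_k,\ell_{k+1}),
\]
and let $(n_i)$ be the increasing enumeration of $\bigcup_kA_k$. Let $f$ be
a cylinder function of the first $k-1$ factors, and let $n\in A_k$. For
$m<k$, the period $2\ell_{m+1}$ of $\tau_m$ divides $n$. Hence
\[
 T_{1/p}^nf=f\cdot c_{k,1/p}^{(n)}\cdot\prod_{m>k}c_{m,1/p}^{(n)}.
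\]
Since $n\le2^{-k}\ell_{k+1}$, independence and \eqref{eq:tail} yield
\[
 \left\|T_{1/p}^nf-f\,c_{k,1/p}^{(n)}\right\|_p
 \le\varepsilon_k\left\|f\right\|_p,\qquad
 \varepsilon_k\coloneqq2\sum_{m\ge k}2^{-m/p}.
\]
On the other hand,
\[
 \left\|\frac1{k!}\sum_{n\in A_k}c_{k,1/p}^{(n)}\right\|_{L_p(\mu_k)}
 =\left\|\frac1{k!}\sum_{n\in A_k}e_{k,1/p}\circ\tau_k^n
   \right\|_{L_p(\mathbb P_k)}
 \ge\left|\int e_{k,1/p}\,d\mathbb P_k\right|=|G_k(1/p)|.
\]
Using independence once more, we find that
\[
 \left\|\frac1{k!}\sum_{n\in A_k}T_{1/p}^nf\right\|_p
 \ge\bigl(|G_k(1/p)|-\varepsilon_k\bigr)\left\|f\right\|_p.
\]
For $N_k\coloneqq1!+\cdots+k!$, the first $N_k$ terms of $(n_i)$ form
$A_1\cup\cdots\cup A_k$, and $k!/N_k\to1$. This proves (b) for cylinder
functions. The averages are contractions, so the general case follows by
density.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}

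\begin{proof}
Let $\xi$ be the two-valued variable of \eqref{eq:xi}. Apply
Proposition~\ref{prop:realization} with $\sigma_k=\sgn\xi$ and
$h_k=|\xi|^p$ for all $k$. Then
\[
 G_k(1/p')=\mathbb E\bigl(\sgn(\xi)\,|\xi|^{p-1}\bigr)=0,\qquad
 |G_k(1/p)|=|\mathbb E\xi|=\beta_p.
\]
Hence $T\coloneqq T_{1/p}$ is weakly stable, and the upper limit in the
theorem is at least $\beta_p\left\|f\right\|_p$. Theorem~\ref{thm:upper}
gives the reverse inequality. Finally, every nonatomic standard probability
space is isomorphic to $(0,1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exponents}}

\begin{proof}
\textbf{(i)$\Rightarrow$(ii).} Theorem~\ref{thm:upper} and $\beta_2=0$ show
that $2\notin E$. Suppose that $\sum_{p\in E}1/(pp')=\infty$. We follow the
argument of \cite[Section~3.2]{Huang} to reach a contradiction.

Let $|f|,|g|\le1$. The functions
\[
 \varphi_n(z)\coloneqq\int g\,T_z^nf\,d\mu
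\]
are analytic and bounded by one on $\Sigma$. Every locally uniform limit of
a subsequence vanishes at $1/p$ for $p\in E$. The real zeros $\theta$ of a
nonzero bounded analytic function on $\Sigma$ satisfy the Blaschke condition
$\sum\theta(1-\theta)<\infty$. Hence all these limits are zero, and Montel's
theorem gives $\varphi_n\to0$ on $\Sigma$. In particular, the unitary
$T_{1/2+it}$ is weakly stable for every $t\in\mathbb R$.

Fix $p\in E$, a function $f$ with $|f|\le1$, and integers
$1\le n_1<n_2<\cdots$. Put $F_N(z)\coloneqq\frac1N\sum_{k\le N}T_z^{n_k}f$.
Then $\left\|F_N(z)\right\|_{1/\Re z}\le1$. By Theorem~\ref{thm:upper} for
the exponent $2$,
\begin{equation}\label{eq:middle}
 \left\|F_N(1/2+it)\right\|_2\longrightarrow0\qquad(t\in\mathbb R).
\end{equation}
For a simple function $g$ with $\left\|g\right\|_{p'}=1$, consider
\[
 \psi(z)\coloneqq\int\sgn(g)\,|g|^{p'(1-z)}F_N(z)\,d\mu.
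\]
This function is analytic on $\Sigma$, and H\"older's inequality gives
$|\psi|\le1$ and $|\psi(1/2+it)|\le\left\|F_N(1/2+it)\right\|_2$.

Choose a closed vertical strip inside $\Sigma$ which has $1/p$ in its
interior and the line $\Re z=1/2$ as one side. Write the harmonic measure of
that side at $1/p$ as $\alpha\kappa$, where $\alpha>0$ and $\kappa$ is a
probability measure. Subharmonicity of $\log|\psi|$ and Jensen's inequality
give, after taking the supremum over $g$,
\[
 \left\|F_N(1/p)\right\|_p
 \le\left(\int\left\|F_N(1/2+it)\right\|_2\,d\kappa(t)\right)^{\alpha}.
\]
The right side tends to zero by \eqref{eq:middle} and dominated convergence.
By density, $T_{1/p}$ satisfies \eqref{eq:BH} at every vector. This
contradicts (i).

\medskip
\noindent\textbf{(ii)$\Rightarrow$(i).} We build measures with prescribed
vanishing moments, as in the usual proof of the M\"untz--Sz\'asz theorem
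\cite[Chapter~15]{Rudin}. Fix $q\in E$ and put
\[
 Z\coloneqq\{1/p,\,1/p':p\in E\}\setminus\{1/q\}.
\]
By (ii), $\sum_{\theta\in Z}\theta(1-\theta)<\infty$. Hence
\[
 B(z)\coloneqq
 \prod_{\theta\in Z,\ \theta\le1/2}\frac{z-\theta}{z+\theta}\
 \prod_{\theta\in Z,\ \theta>1/2}\frac{\theta-z}{2-z-\theta}
\]
converges locally uniformly on $\Sigma$. It is real on $(0,1)$, and its zero
set is $Z$. Each factor has modulus at most one. The derivatives of the
factors are bounded by $2\theta/|z|^2$ and $2(1-\theta)/|1-z|^2$,
respectively. Thus $|B'(z)|\le C(|z|^{-2}+|1-z|^{-2})$ on $\Sigma$. Put
\[
 G(z)\coloneqq z^2(1-z)^2e^{z^2}B(z).
\]
The functions $t\mapsto G(\theta+it)$ and their derivatives are bounded in
$L_2(\mathbb R)$, uniformly for $0<\theta<1$. By Plancherel's theorem and the
Cauchy--Schwarz inequality, they are Fourier transforms of functions with
uniformly bounded $L_1$-norms. Lemma~\ref{lem:mellin} provides a measure
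$\nu$ as in \eqref{eq:mellin}. Replacing $\nu$ by its real part does not
change the values on $(0,1)$, so we take $\nu$ real.

On $\Xi\coloneqq(0,\infty)$, let $P$ be $|\nu|$ normalized to a probability
measure. Put
\[
 \sigma\coloneqq\frac{d\nu}{d|\nu|},\qquad
 h(s)\coloneqq s\Big/\int s\,dP(s),\qquad
 G^{(q)}(z)\coloneqq\int\sigma h^z\,dP.
\]
For $0<\theta<1$, the number $G^{(q)}(\theta)$ is a positive multiple of
$G(\theta)$. Therefore $G^{(q)}(1/q)\ne0$. For every $p\in E$ we have
$1/p\ne1/p'$, so at least one of these points lies in $Z$. It follows that
\[
 G^{(q)}(1/p)\,G^{(q)}(1/p')=0\qquad(p\in E).
\]
The set $E$ is countable. Apply Proposition~\ref{prop:realization} to a
sequence in which the data attached to each $q\in E$ occur infinitely often.
Parts (a) and (b) give (i).
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Let $T$ and $(n_k)$ be given by Theorem~\ref{thm:example}, and recall that
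$T$ preserves real functions. The symmetric $p$-stable integral
\cite[Chapter~3]{ST} is a linear map $I$ from real $L_p(0,1)$ to real random
variables such that
\[
 \mathbb E\,e^{iI(g)}=\exp\bigl(-\left\|g\right\|_p^p\bigr).
\]
Thus $I(g)$ has the law of $\left\|g\right\|_pI(1)$. For $r<p$, the map $I$
is a nonzero multiple of an isometry into $L_r$.

Since $T$ is an invertible isometry, the process $X_n\coloneqq I(T^n1)$,
$n\in\mathbb Z$, is stationary. Its law on $\mathbb R^{\mathbb Z}$ is
nonatomic, so the path space is isomorphic to $(0,1)$. Let $\tau$ be the
shift and $f$ the zeroth coordinate. Then $f\circ\tau^n\to0$ weakly in $L_r$,
because $T^n1\to0$ weakly and $I$ is bounded. The $N$th average in the
statement has the law of
\[
 \left\|\frac1N\sum_{k=1}^NT^{n_k}1\right\|_p\cdot f.
\]
The scalar factor has upper limit $\beta_p>0$, which proves the remaining
assertions.
\end{proof}

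\begin{proof}[Proof of Corollary~\ref{cor:classification}]
Suppose that $\iota:L_p(0,1)\to X$ is an isometry and that
$Q:X\to L_p(0,1)$ is a contraction with $Q\iota=\mathrm{id}$. For a
contraction $T$ of $L_p(0,1)$, we have $(\iota TQ)^n=\iota T^nQ$ for
$n\ge1$. So our examples pass to $X$, together with weak stability and the
size of the averages.

(i) The cases $p=2$ and $\mu$ purely atomic are covered by
Theorem~\ref{thm:upper} and by M\"uller and Tomilov~\cite{MT}, respectively.
If $\mu$ is not purely atomic, choose a nonatomic set of finite positive
measure and a countably generated nonatomic $\sigma$-algebra on it. The
inclusion and the conditional expectation give $\iota$ and $Q$. Now use
Theorem~\ref{thm:example} for $p>1$, $p\ne2$, and
Corollary~\ref{cor:stable} for $p=1$.

(ii) Let $d\in L_1(\mathcal M)_+$ be the density of the given state. Its
centralizer contains a copy of $L_\infty(0,1)$ on which the state is
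Lebesgue measure, and this copy commutes with $d$. For $1<q<\infty$, the map
$f\mapsto fd^{1/q}$ therefore extends to an isometry
$\iota_q:L_q(0,1)\to L_q(\mathcal M)$. Moreover,
\[
 \Tr\bigl(\iota_{p'}(g)\,\iota_p(f)\bigr)=\int_0^1 gf.
\]
Take $\iota=\iota_p$ and $Q=\iota_{p'}^*$, and apply
Theorems~\ref{thm:example} and~\ref{thm:upper}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHR} M.~A. Akcoglu, J.~P. Huneke and H.~Rost,
\emph{A counter example to the Blum Hanson theorem in general spaces},
Pacific J. Math. \textbf{50} (1974), 305--308.

\bibitem{AS72} M.~A. Akcoglu and L.~Sucheston,
\emph{On operator convergence in Hilbert space and in Lebesgue space},
Period. Math. Hungar. \textbf{2} (1972), 235--244.

\bibitem{AS75} M.~A. Akcoglu and L.~Sucheston,
\emph{Weak convergence of positive contractions implies strong convergence
of averages}, Z. Wahrsch. Verw. Gebiete \textbf{32} (1975), 139--145.

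\bibitem{Bellow} A.~Bellow,
\emph{An $L^p$-inequality with application to ergodic theory},
Houston J. Math. \textbf{1} (1975), 153--159.

\bibitem{BH} J.~R. Blum and D.~L. Hanson,
\emph{On the mean ergodic theorem for subsequences},
Bull. Amer. Math. Soc. \textbf{66} (1960), 308--311.

\bibitem{CW} J.~Chmieli\'nski and P.~W\'ojcik,
\emph{Approximate symmetry of Birkhoff orthogonality},
J. Math. Anal. Appl. \textbf{461} (2018), 625--640.

\bibitem{DL} A.~I. Danilenko and M.~Lema\'nczyk,
\emph{Ergodic cocycles of IDPFT systems and non-singular Gaussian actions},
Ergodic Theory Dynam. Systems \textbf{42} (2022).

\bibitem{Grivaux} S.~Grivaux,
\emph{The Blum--Hanson property}, Concr. Oper. \textbf{6} (2019), 92--105.

\bibitem{HS} U.~Haagerup and E.~St\o rmer,
\emph{Equivalence of normal states on von Neumann algebras and the flow of
weights}, Adv. Math. \textbf{83} (1990), 180--262.

\bibitem{Hiai} F.~Hiai,
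\emph{Lectures on Selected Topics in von Neumann Algebras}, EMS Press, 2021.

\bibitem{Huang} J.~Huang,
\emph{Completely symmetric subspaces of noncommutative $L_p$-spaces},
arXiv:2610.18041.

\bibitem{JK} L.~K. Jones and V.~Kuftinec,
\emph{A note on the Blum--Hanson theorem},
Proc. Amer. Math. Soc. \textbf{30} (1971), 202--203.

\bibitem{Kakutani} S.~Kakutani,
\emph{On equivalence of infinite product measures},
Ann. of Math. (2) \textbf{49} (1948), 214--224.

\bibitem{Lamperti} J.~Lamperti,
\emph{On the isometries of certain function-spaces},
Pacific J. Math. \textbf{8} (1958), 459--466.

\bibitem{LMP} P.~Lef\`evre, \'E.~Matheron and A.~Primot,
\emph{Smoothness, asymptotic smoothness and the Blum--Hanson property},
Israel J. Math. \textbf{211} (2016), 271--309.

\bibitem{MT} V.~M\"uller and Y.~Tomilov,
\emph{Quasisimilarity of power bounded operators and Blum--Hanson property},
J. Funct. Anal. \textbf{246} (2007), 385--399.

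\bibitem{NS} M.~Nussbaum and A.~Szko\l a,
\emph{The Chernoff lower bound for symmetric quantum hypothesis testing},
Ann. Statist. \textbf{37} (2009), 1040--1057.

\bibitem{PX} G.~Pisier and Q.~Xu,
\emph{Non-commutative $L^p$-spaces}, Handbook of the Geometry of Banach
Spaces, Vol.~2, North-Holland, 2003, 1459--1517.

\bibitem{Rudin} W.~Rudin,
\emph{Real and Complex Analysis}, third edition, McGraw-Hill, 1987.

\bibitem{ST} G.~Samorodnitsky and M.~S. Taqqu,
\emph{Stable Non-Gaussian Random Processes}, Chapman \& Hall, 1994.

\bibitem{Terp} M.~Terp,
\emph{$L^p$ spaces associated with von Neumann algebras},
Notes, Copenhagen University, 1981.

\bibitem{YK} F.~J. Yeadon and P.~E. Kopp,
\emph{Inequalities for non-commutative $L^p$-spaces and an application},
J. London Math. Soc. (2) \textbf{19} (1979), 123--128.

\end{thebibliography}
\end{document}
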